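\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{indentfirst}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{P}}
\newcommand{\Ud}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Lagrangian spheres as vanishing cycles\\
and the kernel of symplectic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the symplectic monodromy of the smooth hypersurface
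sections of degree $d\ge4$ of a projective manifold is never faithful:
its kernel contains a non-abelian free group. This applies to the
moduli space of the quintic threefold. The symplectic monodromy of an
isolated hypersurface singularity of multiplicity at least five is not
faithful either, whatever the dimension. We also give a stable answer
to Donaldson's question on vanishing cycles. A Lagrangian sphere in a
hypersurface section becomes a vanishing cycle in higher degree if and
only if it bounds a Lagrangian disc in the ambient manifold. This is
always the case for even-dimensional hypersurfaces of projective space.
\end{abstract}

Arnold \cite{Arn95} pointed out that the monodromy of a family of
complex hypersurfaces is symplectic, and Seidel \cite{Sei08a} showed
that it then remembers much more of the family than its smooth isotopy
class does. Global Picard-Lefschetz theory thus attaches a symplectic
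mapping class to each loop of smooth hypersurfaces, and a Lagrangian
sphere to each nodal degeneration. Is any information lost on the way?
Which Lagrangian spheres are obtained? The second question is
Donaldson's \cite{Don00}, and vanishing cycles were also the motivation
for V\'erine's study of Bohr-Sommerfeld Lagrangians \cite{Ver18}. We
answer the first question in all degrees from four on, and the second
one in a stable form. The setting is the following.

\begin{defi}
Let $Z$ be a connected complex projective manifold of dimension
$N=n+1\ge3$, $L$ a very ample line bundle and $\omega$ a K\"ahler form
in $c_1(L)$. Let $\Ud_d\subset H^0(Z,L^d)$ be the set of sections that
vanish transversally, and $X$ the zero-set of a base point of $\Ud_d$.
Parallel transport defines the \emph{symplectic monodromy}
$$\mu_d:\pi_1(\Ud_d)\to\pi_0\Symp(X,\omega).$$
A \emph{vanishing path} is a path of sections, affine near its end,
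that starts at the base point and stays in $\Ud_d$ until its endpoint.
There the zero-set has a single node, at which the derivative of the
path does not vanish. A vanishing path has a \emph{meridian} in
$\pi_1(\Ud_d)$ and a \emph{vanishing cycle}, which is a Lagrangian
sphere in $X$ with a parametrisation defined up to isotopy and
$\mathrm O(N)$.
\end{defi}

The main theorem reads:

\begin{theo}\label{kernel}
For every $d\ge4$, the kernel of $\mu_d$ contains a non-abelian free
group. Moreover, each vanishing cycle arises, up to Lagrangian isotopy,
from infinitely many vanishing paths whose meridians are pairwise
distinct.
\end{theo}
\noindent
For $Z=\CP^N$ and $L=\mathcal O(1)$, the orbifold fundamental group of
the moduli space of hypersurfaces is the quotient of $\pi_1(\Ud_d)$ by
a central subgroup. A non-abelian free group meets this subgroup
trivially, so the first assertion holds for the moduli space as well.
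When $d$ is composite, one might blame the parameter space: it misses
some smooth limits of hypersurfaces \cite{Mor75}, and loops around these
have monodromy of finite order. Quintics of dimension $n\ge3$ have no
such limits, by a theorem of Ottem-Schreieder \cite{OS20}. In
particular, \emph{the fundamental group of the whole moduli space of the
quintic threefold does not embed, by monodromy, in its symplectic
mapping class group.}

\medskip

Carlson-Toledo \cite{CT99} proved that the monodromy action of
hypersurfaces on \emph{homology} has a large kernel; for the smooth
mapping class group, see \cite{Hai23,RW23}. These results do not decide
the symplectic question, because when $n\ge2$ the symplectic monodromy
is often faithful where the smooth one is far from being so. This is
the case for the singularities $A_m$, by Khovanov-Seidel \cite{KS02};
see also \cite{BT11} for the simple surface singularities and
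\cite{Smi12} for intersections of two quadrics. For plane curve
singularities, where smooth and symplectic mapping classes agree,
Wajnryb \cite{Waj99} found a kernel for $E_6$. We know of no earlier
example of a hypersurface singularity of higher dimension with
unfaithful symplectic monodromy. It turns out that this is the rule:

\begin{theo}\label{singularity}
Let $f:(\C^N,0)\to(\C,0)$, $N\ge3$, be an isolated singularity of
multiplicity at least $5$. Let $M$ be its Milnor fibre and $\Lambda^*$
the complement of the discriminant in the base of a versal deformation.
Then the kernel of the symplectic monodromy
$\pi_1(\Lambda^*)\to\pi_0\Symp_c(M)$ contains an element of infinite
order.
\end{theo}

As for Donaldson's question, Corti-Smith \cite{CS05} and Greer
\cite{Gre20} found Lagrangian spheres in projective threefolds that are
not vanishing cycles. For plane curves, on the other hand, Salter
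\cite{Sal19} characterised vanishing cycles by a winding number
condition. We prove a criterion of this kind in higher dimensions,
provided the degree is allowed to grow. Let $S$ be a Lagrangian sphere
in $X=\{\sigma=0\}$, where $\sigma\in\Ud_d$ and $d\ge1$.
\begin{itemize}
\item
Suppose that $s\in H^0(Z,L^k)$ does not vanish on $S$ and that
$\sigma'\in\Ud_{d+k}$ is very close to $\sigma s$. Parallel transport
along the segment from $\sigma s$ to $\sigma'$ is defined near $S$. It
carries $S$ to a Lagrangian sphere in $\{\sigma'=0\}$, which we call a
\emph{stabilisation of $S$ of degree $d+k$}.
\item
We say that $S$ \emph{vanishes in degree $d+k$} if some Lagrangian
sphere isotopic to $S$ has a stabilisation of degree $d+k$ that is
isotopic to a vanishing cycle.
\end{itemize}

\begin{theo}\label{stable}
The following conditions are equivalent:
\begin{enumerate}[(i)]
\item $S$ bounds an embedded Lagrangian disc in $Z$;
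\item $S$ vanishes in all sufficiently large degrees;
\item $S$ vanishes in some degree.
\end{enumerate}
For $Z=\CP^{n+1}$, they always hold when $n$ is even. When $n$ is odd,
they amount to the vanishing, for some parametrisation of $S$, of a
class in $\pi_n(\mathrm{SU}(n+1))\cong\Z$.
\end{theo}
\noindent
For instance, every Lagrangian sphere in a smooth surface of $\CP^3$ is
stably a vanishing cycle. Our proof gives no bound on the degree needed.
Let us also stress that theorem \ref{kernel} says nothing about cubics.

In section \ref{local} we study a pencil in which one quadric moves
while a parallel one stays still. When the first quadric turns around
the second, its vanishing cycle comes back to itself but its thimble
does not. In section \ref{global} we implant this pencil in the families
of theorems \ref{kernel} and \ref{singularity}. The loops so obtained
are shown to be non-trivial by means of cyclic covers, an idea we take
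from \cite{CT99}. In section \ref{abundant} we prove theorem
\ref{stable} with holomorphic sections concentrated along a Lagrangian,
following Duval-Sibony \cite{DS95}, Guedj \cite{Gue99} and V\'erine
\cite{Ver18}. Pencils adapted to a Morse function on a Lagrangian
appear, in the symplectic category, in \cite{AMP05}, and Gayet
\cite{Gay19} used peak sections to produce Lagrangians in hypersurfaces
of large degree.

\section{Vanishing cycles...}\label{local}

We recall some standard facts, for which we refer to
\cite[Section 16]{Sei08b}. In a family of complex hypersurfaces of a
K\"ahler manifold, parallel transport moves each point orthogonally to
its hypersurface, and it is symplectic wherever it is defined. A
parametrised Lagrangian sphere $\iota$ has a Dehn twist $\tau_\iota$.
The symplectic isotopy class of $\tau_\iota$ depends only on the
Lagrangian isotopy class of $\iota$, and
$\phi\tau_\iota\phi^{-1}=\tau_{\phi\circ\iota}$ for every
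symplectomorphism $\phi$. The monodromy of a meridian is the twist along
the vanishing cycle. Finally, for a holomorphic function with a
non-degenerate critical point, the thimble over a straight segment is a
stable manifold of a gradient field. It therefore depends continuously
on the function, the segment and the K\"ahler form.

Let $q=z_1^2+\dots+z_N^2$ and let $B\subset\C^N$ be the closed ball of
radius $2$. Let $\mathcal E$ be the Banach space of bounded holomorphic
functions on the ball of radius $3$ that vanish at the origin together
with their differential. For $c\in\C$ and $E\in\mathcal E$, we set
$$P_{c,E}:=(q-c)(q-1)+E,\qquad X_{c,E}:=\{P_{c,E}=0\}\cap B.$$
Away from $\{q=1\}$, the hypersurface $X_{c,E}$ is the level set
$\{f_E=c\}$ of
$$f_E:=q+\frac{E}{q-1}.$$
The parameter $c$ will vary in
$$K:=\{c\in\C:\ 0<|c|\le\tfrac74,\ |c-1|\ge\tfrac14\},$$
with base point $b:=1/2$. The group $\Phi:=\pi_1(K,b)$ is free on two
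counterclockwise loops. The loop $\beta$ is the circle $|c-1|=1/2$. The
loop $\gamma$ follows the segment $[0,b]$, turns around $0$ on a small
circle and comes back.

\begin{lem}\label{smooth}
If $E$ is small enough, then $X_{c,E}$ is smooth and transverse to
$\partial B$ for every $c\in K$, and the only singular point of
$X_{0,E}$ is a node at the origin.
\end{lem}

\begin{proof}
The hypersurface $X_{c,0}$ is the union of the disjoint quadrics
$\{q=c\}$ and $\{q=1\}$. On $\{q=c\}$, the critical points of $|z|^2$
satisfy $|z|^2=|c|<4$, so both quadrics are transverse to $\partial B$.
As $K\cup\{0\}$ is compact, the assertions persist for small $E$ in the
region $|z|\ge1/2$. In the region $|z|\le1/2$, the function $f_E$ is
$\mathcal C^2$-close to $q$, so it has a unique critical point, which is
non-degenerate. This point is the origin and the critical value is $0$.
\end{proof}

The loop $\beta$ acts trivially on the vanishing cycle:

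\begin{lem}\label{return}
Let $E$ be small and let $\omega$ be a K\"ahler form
$\mathcal C^\infty$-close to the standard form $\omega_0$ near $B$. Then
the vanishing cycle $\iota:S^n\to X_{b,E}$ of the segment $[0,b]$ and
its parallel transport along $\beta$ are defined without leaving $B$.
They are isotopic as parametrised Lagrangian spheres in $X_{b,E}$.
\end{lem}

\begin{proof}
First take $E=0$ and $\omega=\omega_0$. For $\xi\in S^n\subset\R^N$ and
$c\neq0$, the line orthogonal to $\{q=c\}$ at $\sqrt c\,\xi$ is $\C\xi$.
Hence the curves $c\mapsto\sqrt c\,\xi$ are horizontal, parallel
transport preserves the spheres $S_c:=\sqrt c\,S^n$, and the vanishing
cycle is $S_b$. For $(E,\omega)$ close to $(0,\omega_0)$, the sphere
$\iota(S^n)$ is thus close to $S_b$.

Now consider the parameter space
$$T:=\big(\{|c-1|=\tfrac12\}\times[0,1]\big)\ \cup\
\big(\{|c-1|\le\tfrac12\}\times\{0\}\big).$$
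To $(c,s)\in T$ we attach the hypersurface $\{f_{sE}=c\}$ if $s>0$, and
the quadric $\{q=c\}$ if $s=0$. We only look at it near $S_c$. There
these hypersurfaces form a smooth family, because $c\ne0$ on $T$ and
$|c-1|=1/2$ whenever $s>0$.

The loop $\beta\times\{1\}$ is contractible in $T$. Fix, independently
of $E$ and $\omega$, a contraction through piecewise smooth loops based
at $(b,1)$. For $(E,\omega)=(0,\omega_0)$, parallel transport along any
of these loops keeps $S_b$ within the spheres $S_c$. By compactness and
continuous dependence, for $(E,\omega)$ close to $(0,\omega_0)$,
parallel transport along all of them is defined on $\iota(S^n)$. This
gives a continuous family of Lagrangian embeddings $S^n\to X_{b,E}$,
which joins the transport of $\iota$ along $\beta$ to $\iota$ itself.
\end{proof}

We next show that the complement of the hypersurface tells a different
story. Fix an integer $d\ge4$. Choose an integer $k\ge N+1$ such that,
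with $\alpha:=-k/d$ and $t:=e^{2\pi i\alpha}$,
\begin{equation}\label{choice}
t^2\ne1\ \text{ if $N$ is even},\qquad \re t<0\ \text{ if $N$ is odd}.
\end{equation}
One can take $t=e^{2\pi i/d}$ in the first case and
$t=e^{2\pi i\lfloor d/2\rfloor/d}$ in the second. In both cases
$t\neq1$. Set $\ep:=(-1)^N$ and
$$F_{c,E}:=\{(z,u)\in B\times\C:\ u^dP_{c,E}(z)=1\},\qquad
\theta:=u^k\,\dd z_1\wedge\dots\wedge\dd z_N.$$
So $F_{c,E}$ is a cyclic cover of $B\setminus X_{c,E}$, on which
$\theta=P_{c,E}^\alpha\,\dd z$.

Fix a small $E$. By lemma \ref{smooth} and Ehresmann's theorem, the
$F_{c,sE}$ form a locally trivial fibration over
$K\times\{s\in\C:|s|<2\}$. Hence
$$H:=H_N(F_{b,E};\C)$$
is a representation of $\Phi$. Each class $a\in H$ has a \emph{period}
$\int_a\theta$, which is a holomorphic function of $(c,s)$ for $c$ near
$b$ and $|s|<2$. The action of $\Phi$ corresponds to analytic
continuation in $c$. In particular, the classes whose period vanishes
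identically form a subrepresentation $R\subset H$.

\begin{prop}\label{periods}
The representation $H/R$ has a two-dimensional subquotient on which
$\gamma$ and $\beta$ act by the matrices
$$M_\gamma=\begin{pmatrix}\ep t&(1-\ep)t\\0&1\end{pmatrix},\qquad
M_\beta=\begin{pmatrix}1&0\\1-t&t^2\end{pmatrix}.$$
\end{prop}

Before proving this, we record what we need about these matrices. Let
$\Gamma'$ be the commutator subgroup of the group they generate, and let
$C:=M_\gamma M_\beta M_\gamma^{-1}M_\beta^{-1}$.

\begin{lem}\label{group}
The matrix $C$ has infinite order. No subgroup of finite index of
$\Gamma'$ is diagonalisable or commutes with $M_\gamma$. If $N$ is odd,
then $M_\gamma$ and $M_\beta$ have no common eigenvector.
\end{lem}

\begin{proof}
If $N$ is even, $M_\gamma$ is diagonal with distinct eigenvalues, and
$M_\beta$ is lower triangular but not diagonal. So $C$ is a non-trivial
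lower triangular unipotent matrix. Its non-zero powers are neither
diagonalisable nor in the centraliser of $M_\gamma$.

If $N$ is odd, then
$$M_\gamma M_\beta-M_\beta M_\gamma
=(1-t)\begin{pmatrix}2t&-2t(1+t)\\1+t&-2t\end{pmatrix}.$$
The determinant of this matrix is $2t(1-t)^2(1+t^2)$, and it also equals
$\det(M_\beta M_\gamma)\det(C-1)=-t^3(2-\operatorname{tr}C)$. With
$\tau:=t+t^{-1}<0$, we get
$$\operatorname{tr}C=2+2\tau(\tau-2)>2.$$
Hence there is no common eigenvector, and all non-zero powers of $C$
have the same two eigenlines. Suppose that $\Gamma'$ has an abelian
subgroup of finite index. Then some non-zero powers of $C$ and
$M_\gamma CM_\gamma^{-1}$ commute, so $M_\gamma$ permutes the two
eigenlines. The same is true of $M_\beta$. Neither matrix exchanges
these lines, since their traces $1-t$ and $1+t^2$ are non-zero. So they
have a common eigenvector, which is absurd. As the centraliser of
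$M_\gamma$ is abelian, the lemma follows.
\end{proof}

\begin{proof}[Proof of proposition \ref{periods}]
Restricting periods to $s=0$ maps $H/R$ equivariantly onto a space $V$
of germs of functions of $c$. We will find the two-dimensional
representation inside $V$. The computation is the classical one for
Euler's hypergeometric integrals.

Let $\alpha$ be a complex variable for a moment. For $\re\alpha>0$ and
$0<c<1$, set
\begin{align*}
I(c)&:=\int_0^cx^{N/2-1}(c-x)^\alpha(1-x)^\alpha\,\dd x,\\
J(c)&:=e^{i\pi\alpha}\int_c^1x^{N/2-1}(x-c)^\alpha(1-x)^\alpha\,\dd x.
\end{align*}
Replacing the endpoints $c$ and $1$ by small loops extends these
functions, and their analytic continuations in $c$, holomorphically to
all $\alpha\notin\Z$. In terms of Euler's beta function $\mathrm B$,
\begin{align}
I(c)&=c^{N/2+\alpha}\sum_{j\ge0}\binom{\alpha}{j}
\mathrm B\big(\tfrac N2+j,\alpha+1\big)(-c)^j,\label{seriesI}\\
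J(c)&=e^{i\pi\alpha}(1-c)^{2\alpha+1}\sum_{j\ge0}\binom{N/2-1}{j}
\mathrm B(\alpha+1+j,\alpha+1)(c-1)^j.\label{seriesJ}
\end{align}
Therefore $\gamma\cdot I=\ep tI$ and $\beta\cdot J=t^2J$.

For $\re\alpha>0$, the function
$W(c):=\int_0^1x^{N/2-1}(c-x)^\alpha(1-x)^\alpha\,\dd x$, with the
principal branch, is holomorphic on $\C\setminus(-\infty,1]$. Its
boundary values on $(0,1)$ from above and from below are
$$W_+=I+J,\qquad W_-=I+t^{-1}J.$$
The loop $\beta$ leaves $b$ through the lower half-plane and crosses the
real axis to the right of $1$, so $\beta\cdot W_-=W_+$. The loop
$\gamma$ goes through the upper half-plane first and crosses the
negative axis, so $\gamma\cdot W_+=tW_-$. It follows that
$$\beta\cdot I=I+(1-t)J,\qquad\gamma\cdot J=J+(1-\ep)tI.$$
By analytic continuation in $\alpha$, all these relations hold for
$\alpha=-k/d$. They are the relations given by $M_\gamma$ and $M_\beta$.

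We claim that $I$ and $J$ are linearly independent. First, $I\ne0$,
since the coefficients of (\ref{seriesI}) are non-zero for large $j$. If
$N$ is odd, the claim then follows from the last assertion of lemma
\ref{group}. If $N$ is even, then $2\alpha\notin\Z$ by (\ref{choice}),
so the first coefficient of (\ref{seriesJ}) is non-zero. In that case
$I$ and $J$ are eigenvectors of $\gamma$ for the distinct eigenvalues
$t$ and $1$.

It remains to see that $I$ belongs to $V$; then so does
$J=(1-t)^{-1}(\beta\cdot I-I)$. Let $\ell$ be the path that goes from
$0$ along the real axis, turns counterclockwise around $c$ on a small
circle, and comes back to $0$. The map
$$\ell\times S^n\to B\setminus X_{c,0},\qquad(x,\xi)\mapsto\sqrt x\,\xi,$$
collapses each of the two ends to a point. Lift it to $F_{c,0}$ by
following along $\ell$ the branch of $((c-x)(1-x))^{-1/d}$ that is
positive at the start. This gives a map $S^N\to F_{c,0}$. The form
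$\dd z$ pulls back to $\frac12x^{N/2-1}\dd x\wedge\mathrm{vol}_{S^n}$,
so the period of this cycle is
$\frac12\mathrm{vol}(S^n)(1-t)I(c)$.
\end{proof}

\section{...Forget their vanishing paths}\label{global}

In this section we prove theorems \ref{kernel} and \ref{singularity}. In
both cases the commutator of $\beta$ and $\gamma$ lies in the kernel by
lemma \ref{return}, and proposition \ref{periods} shows that it is
non-trivial. To get a free group, we use two more results.
\begin{itemize}
\item
The monodromy of a smooth projective family over a smooth connected
algebraic base acts semisimply on complex homology
(Deligne \cite[Th\'eor\`eme 4.2.6]{Del71}).
\item
A subgroup of $\mathrm{GL}_r(\C)$ either has a solvable subgroup of
finite index or contains a non-abelian free group (Tits \cite{Tit72}).
\end{itemize}

\begin{proof}[Proof of theorem \ref{kernel}]
\emph{The pencil.} Fix a point $p\in Z$ and sections $w,z_1,\dots,z_N$
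of $L$ such that $w(p)\ne0$ and the $z_j/w$ are local coordinates
centred at $p$, in which $\omega$ is standard at $p$. Multiply the $z_j$
by a large constant and $\omega$ by its square; the latter change does
not affect parallel transport. Then the chart contains the ball of
radius $3$, and $\omega$ is as close to $\omega_0$ on it as lemma
\ref{return} requires. We trivialise $L^d$ over the chart by $w^d$.

Let $\mathcal E_d\subset H^0(Z,L^d)$ be the space of sections that
vanish at $p$ together with their derivative. Since $d\ge4$, for
$E\in\mathcal E_d$ the function $P_{c,E}$ is the restriction of the
global section
$$P_{c,E}=w^{d-4}\big(q(z)-cw^2\big)\big(q(z)-w^2\big)+E.$$
The only common zero of $\mathcal E_d$ is $p$, and $P_{c,E}(p)=c$. By
Bertini's theorem, for each $c\neq0$, the set of $E$ such that
$P_{c,E}\notin\Ud_d$ is a proper algebraic subset of $\mathcal E_d$. As
$c$ runs over $(0,b]$ and over the circle $\beta$, these subsets sweep
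out a set of measure zero. Similarly, $P_{0,E}$ vanishes transversally
away from $p$ for generic $E$.

We can thus fix an arbitrarily small $E\in\mathcal E_d$ such that, in
the pencil $c\mapsto P_{c,E}$, the circle $\beta$ is a loop in $\Ud_d$
and the segment from $b$ to $0$ is a vanishing path with node $p$. We
take $P:=P_{b,E}$ as base point. The pencil has finitely many singular
members, so $\gamma$ is the meridian of this path if its circle is small
enough. Since $\Phi$ is free, these two loops define a homomorphism
$\Phi\to\pi_1(\Ud_d)$.

\emph{The monodromies commute.} We have $\mu_d(\gamma)=\tau_\iota$,
where $\iota$ is the vanishing cycle. By lemma \ref{return},
$\mu_d(\beta)\circ\iota$ is isotopic to $\iota$. Hence
$$\mu_d(\beta)\,\tau_\iota\,\mu_d(\beta)^{-1}=\tau_\iota$$
in $\pi_0\Symp(X)$. So the commutator subgroup $\Phi'$ of $\Phi$ is
mapped to $\ker\mu_d$.

\emph{The loops do not commute.} View sections of $L^d$ as homogeneous
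functions on the total space of $L^{-1}$. For $Q\in\Ud_d$, set
$F_Q:=\{Q=1\}\subset L^{-1}$. These cyclic covers of
$Z\setminus\{Q=0\}$ form a locally trivial fibration over $\Ud_d$. The
part of $F_P$ over $B$ is $F_{b,E}$, with $u=w$. The inclusion induces a
$\Phi$-equivariant map
$$j:H\to H_N(F_P;\C).$$
The form $\theta$ is the restriction of
$w^k\,\dd(z_1/w)\wedge\dots\wedge\dd(z_N/w)$. Since $k\ge N+1$, this
form is holomorphic on the whole of $L^{-1}$. Its restriction to each
$F_Q$ has top degree, so it is closed.

Suppose that $j(a)=0$. For $(c,s)$ near $(b,1)$, the section $P_{c,sE}$
lies in $\Ud_d$ and the class $a$ still vanishes in the homology of the
global cover. So the period of $a$ vanishes near $(b,1)$, hence
identically. This proves that $\ker j\subset R$.

Let $\rho$ be the representation of $\pi_1(\Ud_d)$ on the sum of the
non-trivial eigenspaces of the deck group in $H_N(F_P;\C)$. The form
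$\theta$ transforms under the deck group by a non-trivial character, so
the invariant classes of $H$ lie in $R$. Consequently $H/R$ is a
subquotient of $\rho$ as a representation of $\Phi$, and so is the
two-dimensional representation of proposition \ref{periods}.

The representation $\rho$ is semisimple. Indeed, $F_Q$ is the complement
of the ramification divisor in the smooth projective cyclic cover
$\{y^d=Q\}\subset L$, and the deck group acts trivially on this divisor.
By the Thom-Gysin sequence, the two manifolds have the same non-trivial
eigenspaces in homology, and Deligne's theorem applies. The restriction
of $\rho$ to the normal subgroup $\ker\mu_d$ is then semisimple too, by
Clifford's theorem.

Suppose that $\rho(\ker\mu_d)$ has a solvable subgroup of finite index.
The identity component of its Zariski closure is then both reductive and
solvable, so it is a torus. Hence a subgroup of finite index of $\Phi'$
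is diagonalisable in $\rho$, and also in each subquotient. This
contradicts lemma \ref{group}. By Tits' theorem, $\rho(\ker\mu_d)$
contains a non-abelian free group, which lifts to $\ker\mu_d$.

\emph{Vanishing paths.} Compose our vanishing path with the loops
$g\in\Phi'$. The vanishing cycles so obtained are all isotopic to
$\iota$. The meridians are the conjugates of $\gamma$ under $\Phi'$, and
by lemma \ref{group} infinitely many of them are distinct. Since the
discriminant is irreducible, every other vanishing path is homotopic to
a loop followed by ours. The last assertion of the theorem follows by
composing with this loop.
\end{proof}

\begin{proof}[Proof of theorem \ref{singularity}]
Let $B_f$ be a Milnor ball. The group $\pi_1(\Lambda^*)$ does not depend
on the versal deformation, so we use the deformation $f+g$, where $g$
runs over the small polynomials of degree at most $r$, with $r\ge4$
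large. The symplectic monodromy is defined by cutting $g$ off near
$\partial B_f$ (see \cite{KS02}). Near the origin it is given by
parallel transport for the standard form.

Fix a small $\lambda>0$, then a much smaller $\delta>0$. For a
polynomial $E'\in\mathcal E$ of degree at most $r$, set
$$g_c(z):=\lambda\delta^4P_{c,E'}(z/\delta)
=\lambda(q-\delta^2c)(q-\delta^2)+\lambda\delta^4E'(z/\delta).$$
If $E'$ is small enough, then $g_c$ lies in the base of the deformation
for all $c\in K\cup\{0\}$. Moreover,
$$\frac{(f+g_c)(\delta z)}{\lambda\delta^4}=P_{c,E}(z),
\qquad\text{where }E(z):=E'(z)+\frac{f(\delta z)}{\lambda\delta^4}.$$
Since $f$ vanishes to order $5$, the last term is $O(\delta/\lambda)$,
so $E$ is as small as we wish. As before, Sard's theorem provides $E'$
for which $\beta$ is a loop in $\Lambda^*$ and $\gamma$ is the meridian
of a vanishing path with node at the origin. By lemma \ref{return}, the
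commutator of these loops has trivial symplectic monodromy.

The covers $\{(z,u)\in B_f\times\C:u^d(f+g)(z)=1\}$, say for $d=5$, form
a locally trivial fibration over $\Lambda^*$ and carry the closed form
$u^k\dd z$. After rescaling $z$ and $u$, the parts over the ball
$\delta B$ are the $F_{c,E}$. For $(c,s)$ near $(b,1)$, the function
$P_{c,sE}$ is still, after rescaling, a multiple of $f+g$ for some
$g\in\Lambda^*$. So a class of $H$ that vanishes in the homology of the
large cover belongs to $R$, as in the previous proof. The representation
of proposition \ref{periods} is therefore a subquotient of this
homology, and the commutator has infinite order by lemma \ref{group}.
\end{proof}

\section{...Stably account for Lagrangian spheres}\label{abundant}

We now prove theorem \ref{stable}. The heart of the matter is that (i)
implies (ii), so let $D\subset Z$ be a Lagrangian disc with
$\partial D=S\subset X=\{\sigma=0\}$.

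It will be convenient to change $\omega$ within its class, and this does
no harm. Let $\omega_t$ be a segment of K\"ahler forms, $Y$ a smooth
hypersurface transverse to $X$, and $S_1\subset X\setminus Y$ a
Lagrangian sphere for $\omega_1$. Moser's isotopy of $X$ can be chosen
to preserve $X\cap Y$, so it yields $\omega_t$-Lagrangian spheres
$S_t\subset X\setminus Y$. Their stabilisations along $Y$ depend
continuously on $t$, and so does the vanishing cycle of any given path.
Hence, if the stabilisation of $S_1$ is isotopic to a vanishing cycle,
the same holds for $S_0$.

The following is a version, for a disc with boundary on $X$, of the
approximation result in \cite[Section 3]{Ver18}.

\begin{prop}\label{approx}
After an arbitrarily small deformation of $\omega$, $S$ and $D$, there
exist neighbourhoods $U'\subset U$ of $D$, holomorphic coordinates $z$
on $U$ and a non-vanishing holomorphic section $s_0$ of $L|_U$ with the
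following properties:
\begin{itemize}
\item $D$ is the unit ball of $\R^N$ in the coordinates $z$;
\item for every holomorphic function $h$ on $U$, there are sections
$A_k(h)\in H^0(Z,L^k)$ such that $A_k(h)/s_0^k$ converges to $h$
uniformly on $U'$ as $k\to\infty$.
\end{itemize}
\end{prop}

We prove this at the end of the section, after deducing the theorem.

\begin{proof}[Proof of theorem \ref{stable}]
\emph{(i) implies (ii).} We use proposition \ref{approx} and write
$q=\sum z_j^2$ as before. The function $\sigma/s_0^d$ vanishes on $S$,
hence on the complexification $\{q=1\}$ of $S$, near $S$. As $\sigma$
vanishes transversally, near $S$ we have
$$\sigma/s_0^d=(q-1)u$$
for a non-vanishing holomorphic function $u$. Since $S$ is simply
connected, $u$ has a logarithm there. Choose a polynomial $h$ with
$|h-\log u|<1$ on $S$ and set $v:=e^h$. Then $\re(u/v)>0$ near $S$. We
consider the sections
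$$s_k:=A_k(1),\qquad a_k:=A_{d+k}(qv),\qquad b_k:=A_{d+k}(v).$$
We may perturb them as slightly as we wish. So we assume that
$Y_k:=\{s_k=0\}$ is smooth and transverse to $X$, and that
$c\mapsto a_k-cb_k$ is a Lefschetz pencil. For large $k$, the
hypersurface $Y_k$ avoids $U'$.

On $U'$, the function $a_k/b_k$ converges to $q$. It thus has a
non-degenerate critical point near the origin, with critical value
$c_k\to0$. After adding a tiny generic multiple of $b_k$ to $a_k$, the
segment from $1$ to $c_k$ contains no other singular value of the
pencil. It is then a vanishing path. Let $V_k\subset\{a_k-b_k=0\}$ be
its vanishing cycle.

The disc $D$ is the thimble of $q$ over $[0,1]$. Indeed, $D\setminus\{0\}$
is a Lagrangian contained in the real hypersurface $\{\im q=0\}$. It is
therefore tangent to the characteristic direction of this hypersurface,
which is the direction of parallel transport. By continuity of thimbles,
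$V_k$ converges to $S$ in the $\mathcal C^\infty$ topology.

Now consider the segment
$$\sigma_{k,t}:=(1-t)\,\sigma s_k+t\,(a_k-b_k),\qquad t\in[0,1].$$
On a fixed neighbourhood of $S$, and uniformly in $t$,
$$\sigma_{k,t}/s_0^{d+k}\longrightarrow(q-1)\big((1-t)u+tv\big).$$
The second factor does not vanish, so the limit zero-set is the fixed
smooth hypersurface $\{q=1\}$. Hence, for large $k$, parallel transport
from $t=1$ to $t=0$ is defined on $V_k$. It produces Lagrangian spheres
$S_k\subset X\setminus Y_k$ that converge to $S$, and so are isotopic
to $S$.

The complex line containing the segment has finitely many singular
members, since $a_k-b_k\in\Ud_{d+k}$. Deform the segment slightly in
this line, keeping its ends and its initial part, so that it lies in
$\Ud_{d+k}$ for $t>0$. This changes $S_k$ only by a small isotopy. For
small $t>0$, the transport of $S_k$ is a stabilisation of degree $d+k$,
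and the rest of the path carries it to $V_k$. So it is a vanishing
cycle.

\emph{(iii) implies (i).} Follow the isotopy of $S$, the stabilisation,
the isotopy to a vanishing cycle, and then the vanishing path almost to
its end. We obtain an isotopy of isotropic spheres in $Z$, from $S$ to
the boundary of a small thimble, which is an embedded Lagrangian disc.
Since $H^1(S^n;\R)=0$, this isotopy extends to a Hamiltonian isotopy of
$Z$. Hence $S$ bounds a Lagrangian disc.

\emph{The case of $\CP^N$.} Parametrise $S$. It is null-homotopic in
$\CP^N$: for $n\ge3$ because $\pi_n(\CP^N)=0$, and for $n=2$ because its
area is zero. The null-homotopy is unique up to homotopy, as
$\pi_{n+1}(\CP^N)=0$, and it trivialises $T\CP^N$ along $S$. The
differential of the embedding then gives a complex monomorphism
$TS^n\otimes\C\to\C^N$. This extends, uniquely up to homotopy, to an
isomorphism $(TS^n\oplus\R)\otimes\C=\C^N\to\C^N$ of determinant one. We
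get a class in $\pi_n(\mathrm{SU}(N))$. By Bott periodicity this group
is $0$ for even $n$ and $\Z$ for odd $n$.

The class vanishes for the boundary of a parametrised Lagrangian disc.
Conversely, if it vanishes, then $S$ and the boundary of a small
Lagrangian disc are homotopic as formal isotropic immersions. By
Gromov's $h$-principle \cite[Sections 12.4 and 14.1]{EM02}, they are
joined by a path of isotropic immersions. A generic such path consists
of embeddings, since $2n+1<2N$. It extends to a Hamiltonian isotopy, so
(i) holds.
\end{proof}

It remains to construct the sections.

\begin{proof}[Proof of proposition \ref{approx}]
Extend $D$ to a slightly larger Lagrangian disc, parametrised by an
embedding $e$ of a ball of $\R^N$ that sends the unit ball onto $D$.
Choose a Hermitian metric on $L$ with curvature $-2\pi i\omega$. The
bundle $L$ is flat on the disc, so it has a parallel unit section there.

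We first approximate $e$ by a real-analytic embedding $e'$ with
$e'(S^n)\subset X$. To do so, perturb $e$ so that $e|_{S^n}$ is a
real-analytic map to $X$, and embed $Z$ analytically in a Euclidean
space. By Cartan's extension theorem, $e=e_0+(|x|^2-1)e_1$ with $e_0$
real-analytic and $e_1$ smooth. Approximate $e_1$ by a polynomial map
and retract analytically onto $Z$. The resulting embedding $e'$ is
totally real, so its complexification is a chart $z$ near its image.

Choose a real-analytic section of $L$ along $e'$ that is
$\mathcal C^\infty$-close to the parallel one, and let $s_0$ be its
holomorphic extension. The covariant derivative $\nabla s_0$ is small in
the directions tangent to $e'$, and it is complex linear. So the $1$-jet
of $\varphi:=-\log|s_0|$ along $e'$ is $\mathcal C^\infty$-small. After
a $\mathcal C^\infty$-small change of the Hermitian metric, we may
assume that this $1$-jet vanishes. The new curvature form, still written
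$\omega$, is K\"ahler. It is locally a multiple of $\dd\dd^c\varphi$, so
it vanishes on the image of $e'$.

We rename $D$ the image of the unit ball under $e'$, and $S$ its
boundary. Under Moser's identification, the new sphere is
$\mathcal C^1$-close to the old one, hence isotopic to it.

Along $\R^N$, the Hessian of $\varphi$ vanishes on $\R^N$. As $\varphi$
is strictly plurisubharmonic, this Hessian is positive definite on
$i\R^N$, as in \cite{Ver18}. So $\varphi>0$ near $D$, except on $\R^N$.
We change the metric once more, so as to add to $\varphi$, near $D$, a
small smooth non-negative function of $|\re z|^2$ that vanishes exactly
for $|\re z|\le1$. The curvature stays positive and $D$ stays
Lagrangian. On a small neighbourhood $U$ of $D$, we now have $\varphi=0$
on $D$ and $\varphi>0$ on $U\setminus D$.

Let $\chi$ be a cutoff function with compact support in $U$, equal to
$1$ near $D$. There is $\kappa>0$ such that $\varphi\ge2\kappa$ on the
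support of $\dd\chi$. For $h$ holomorphic on $U$, we thus have
$$\|\bar\partial(\chi hs_0^k)\|_{\mathrm L^2}=O(e^{-2\kappa k}).$$
By H\"ormander's theorem \cite[Theorem VIII.6.5]{Dem12}, for large $k$
every $\bar\partial$-closed $(0,1)$-form with values in $L^k$ has a
$\bar\partial$-primitive of smaller $\mathrm L^2$-norm. We obtain
sections $t_k$ with $\|t_k\|_{\mathrm L^2}=O(e^{-2\kappa k})$ such that
$$A_k(h):=\chi hs_0^k-t_k$$
is holomorphic on $Z$. On the interior of
$\{\chi=1,\ \varphi\le\kappa\}$, the function
$A_k(h)/s_0^k-h=-t_k/s_0^k$ is holomorphic, and its $\mathrm L^2$-norm
is $O(e^{-\kappa k})$. It therefore converges to $0$ uniformly on any
relatively compact neighbourhood $U'$ of $D$ in this open set.
\end{proof}

\end{document}
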